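# Instance optimality of adaptive finite element and minimum residual methods beyond two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove instance optimality, without coarsening, for adaptive discretizations of Poisson's equation of any fixed degree. First, a maximum strategy with memory is instance optimal for every load in $H^{-1}$. This holds for the Galerkin method in every dimension, and for the regularized least-squares and DPG methods of Führer, Heuer and Karkulik in two and three dimensions. For Galerkin and least squares, the error contains no oscillation term. Second, for loads in $L^2$, the standard adaptive finite element method is instance optimal in every dimension. This holds for Dörfler marking with any bulk parameter below one, and for classical maximum marking with interior-node refinement.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain, and let $u\in H^1_0(\Omega)$ solve $-\Delta u=f$. Let $\mathbb T$ be the set of conforming bisection refinements of an initial mesh $\mathcal T_0$, and put $n(\mathcal T)=\#\mathcal T-\#\mathcal T_0$.

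An adaptive method producing meshes $\mathcal T_\ell$ is *instance optimal* if there is a constant $C$, independent of $f$, such that for all $\ell$ and all $\mathcal T_*\in\mathbb T$,

$$n(\mathcal T_\ell)>C\,n(\mathcal T_*)\quad\Longrightarrow\quad \operatorname{err}(\mathcal T_\ell)\le C\operatorname{err}(\mathcal T_*).\tag{IO}$$

Thus each computed mesh competes with every mesh of proportionally smaller size. This is stronger than *rate optimality*, which only reproduces algebraic convergence rates.

### Previous results

**Instance optimality.** Diening, Kreuzer and Stevenson [DKS] proved (IO) for the energy error plus oscillation. They treat $d=2$, linear elements, $f\in L^2$ and a modified maximum strategy. The extensions to Crouzeix–Raviart elements [KS] and to higher degree [IP] are also two-dimensional. Other results of this kind use coarsening [BDD, FGN]. Li [Li] records instance optimality of maximum marking beyond two dimensions as open.

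**Classical marking.** Dörfler marking is rate optimal for small bulk parameters [S1, CKNS, CFPP] and, by Diening and Storn [DS], for all parameters below one. Li [Li] proved rate optimality of classical maximum marking with interior-node refinement. To my knowledge, neither rule was known to be instance optimal for any $d\geq 2$.

**Rough loads.** For $f\in H^{-1}$, optimal rates are known given a suitable data approximation routine [S1, CDN]. Kreuzer and Veeser [KV] constructed an oscillation that is dominated by the error.

**Minimum residual methods.** Least squares with its built-in estimator converges [FP], and Dahmen [D] obtains linear convergence and rate optimality under conditions on the load. Other rate results for least squares and DPG use alternative estimators [CP, CH]; see the survey [B]. I know of no instance optimality result for these methods.

### What is new

Theorem 1 proves (IO) for arbitrary $H^{-1}$ loads and for built-in estimators, using a new and simple marking rule. Theorem 2 proves (IO) for the two classical marking rules in every dimension.

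The regularized cases of Theorem 1 rest on an idea of Führer, Heuer and Karkulik [FHK]. They replace $f$ by $Qf$, where $Q$ is the adjoint of a local, bubble-corrected interpolation operator, and compare with the exact solution for the load $Qf$. They use this to estimate errors on a given mesh. We use it to compare *unrelated* meshes: since $Q$ is a local projection, the error is equivalent to a sum of local terms that do not involve the discrete solution.

Two counting arguments turn such locality into (IO). For the Galerkin method and for $L^2$ loads, locality is available without $Q$, by a theorem of Veeser [V].

## 2. Setting and main results

Fix a degree $p\ge1$. All constants, including those in $\lesssim$ and $\simeq$, depend only on $\mathcal T_0$, $p$ and the parameters of the algorithm.

### Meshes

We use newest vertex bisection with the initialization of [DGS], which applies to every conforming $\mathcal T_0$. Let $\mathcal B(\mathcal T)$ be the set of simplices bisected in passing from $\mathcal T_0$ to $\mathcal T$. Then $n(\mathcal T)=\#\mathcal B(\mathcal T)$. Write $\mathcal T\le\mathcal T'$ if $\mathcal B(\mathcal T)\subset\mathcal B(\mathcal T')$.

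Let $\operatorname{refine}(\mathcal T,M)$ be the coarsest conforming refinement of $\mathcal T$ in which all elements of $M$ are bisected. We use three standard facts [BDD, S2, CKNS, DGS].

- **(M1)** The meshes are uniformly shape regular, and touching elements have comparable sizes $h_T=|T|^{1/d}$.
- **(M2)** If $\mathcal T_{j+1}=\operatorname{refine}(\mathcal T_j,M_j)$ for $j<L$, then $n(\mathcal T_L)\lesssim\sum_{j<L}\#M_j$.
- **(M3)** There are meshes $\mathcal T\vee\mathcal T'$ and $\mathcal T\wedge\mathcal T'$ in $\mathbb T$ with bisected sets $\mathcal B(\mathcal T)\cup\mathcal B(\mathcal T')$ and $\mathcal B(\mathcal T)\cap\mathcal B(\mathcal T')$.

The first mesh in (M3) is the overlay. For the second, start from $\mathcal T_0$ and repeatedly refine elements of the intersection. By minimality of refine, each resulting mesh is coarser than both $\mathcal T$ and $\mathcal T'$.

For $R\subset\mathcal T$, let $N(R)$ be the set of elements of $\mathcal T$ that intersect an element of $R$, and let $N^k$ be the $k$-th iterate. Let $\omega_T^k$ be the interior of $\bigcup N^k(T)$, and $\omega_T=\omega_T^1$. For any elementwise quantity $x$ we write
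$$x(R)^2=\sum_{T\in R}x(T)^2.$$
A subscript $*$ or $j$ indicates the mesh $\mathcal T_*$ or $\mathcal T_j$.

We write $\|\cdot\|_\omega$ for the $L^2(\omega)$ norm, and $\|\cdot\|_{-1,\omega}$ for the norm dual to $\|\nabla\cdot\|_\omega$ on $H_0^1(\omega)$. We omit $\omega=\Omega$.

Let $V(\mathcal T)\subset H_0^1(\Omega)$ be the Lagrange space of degree $p$. Let $\Pi$ be the $L^2$ projection onto the piecewise polynomials $\mathbb P_{p-1}(\mathcal T)$. Let $RT(\mathcal T)$ be the Raviart–Thomas space whose divergences form $\mathbb P_{p-1}(\mathcal T)$.

### The regularized load

For an interior vertex $z$ with hat function $\lambda_z$ and star $\omega_z$, put
$$\psi_z=|\omega_z|^{-1}\big((d+1)(d+2)\lambda_z-(d+1)\big)\mathbf 1_{\omega_z},\qquad Jv=\sum_z(v,\psi_z)\lambda_z .$$
Note that $\int\psi_z=1$. Let $\beta_T$ be the product of the barycentric coordinates of $T$. Define $B$ by $Bv|_T\in\beta_T\mathbb P_{p-1}$ and $\Pi Bv=\Pi v$. Set
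$$K=\big(J+B(1-J)\big)\Pi,\qquad (Qf,v)=\langle f,Kv\rangle\quad(v\in L^2(\Omega)).$$
Then $Qf\in\mathbb P_{p-1}(\mathcal T)$. For $p=1$, $Q$ is the operator $Q_h$ of [FHK]. Put
$$\operatorname{osc}(T)=\|f-Qf\|_{-1,\omega_T}.$$

### Four methods

In (G), $d\geq2$ is arbitrary. In the other cases $d\in\{2,3\}$.

**(G) Galerkin, $f\in H^{-1}$.** Let $u_h\in V(\mathcal T)$ be the Galerkin solution. Set
$$\eta(T)=\|f+\Delta u_h\|_{-1,\omega_T},\qquad \operatorname{err}=\|\nabla(u-u_h)\|.$$

**(LS) Regularized least squares, $f\in H^{-1}$.** The pair $(u_h,\sigma_h)\in V(\mathcal T)\times RT(\mathcal T)$ minimizes $\mu(\mathcal T)$, where
$$\mu(T)^2=\|\sigma_h-\nabla u_h\|_T^2+\|Qf+\operatorname{div}\sigma_h\|_T^2 .$$
Set $\eta(T)^2=\mu(T)^2+\operatorname{osc}(T)^2$ and $\operatorname{err}=\|\nabla(u-u_h)\|+\|\nabla u-\sigma_h\|$.

**(LS₀) Standard least squares, $f\in L^2$.** Use $f$ in place of $Qf$ in (LS). Set $\eta=\mu$ and $\operatorname{err}=\|\nabla(u-u_h)\|+\|\nabla u-\sigma_h\|_{H(\operatorname{div})}$.

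**(DPG) Regularized ultraweak DPG, $f\in H^{-1}$.** For
$$\mathbf w=(w,\zeta,v,\tau)\in\mathbb P_{p-1}(\mathcal T)\times\mathbb P_{p-1}(\mathcal T)^d\times V(\mathcal T)\times RT(\mathcal T),$$
define the local residual
$$r_T(\mathbf w)(y,\xi)=(Qf+\operatorname{div}\tau,y)_T+(\tau-\zeta,\nabla y)_T+(\nabla v-\zeta,\xi)_T+(v-w,\operatorname{div}\xi)_T .$$
It depends on $v$ and $\tau$ only through their traces. Measure it in the dual of $\mathbb P_{p+d}(T)^{1+d}$, equipped with the $H^1(T)\times H(\operatorname{div};T)$ norm.

Let $\mathbf u_h$ minimize $\sum_T\|r_T(\mathbf w)\|^2$, and call its first two components $u_h$ and $\sigma_h$. Set $\mu(T)=\|r_T(\mathbf u_h)\|$, $\eta(T)^2=\mu(T)^2+\operatorname{osc}(T)^2$, and
$$\operatorname{err}=\|u-u_h\|+\|\nabla u-\sigma_h\|+\|f-Qf\|_{-1}.$$

### Results

All algorithms follow the loop solve, estimate, mark, refine. They stop if the estimator vanishes.

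**Cumulative maximum marking.** Fix $\gamma\in(0,1]$. Every element has a counter, which is zero when the element is created. In step $j$, increase the counter of each $T\in\mathcal T_j$ by
$$c_j(T)=\frac{\eta_j(T)^2}{\max_{T'\in\mathcal T_j}\eta_j(T')^2}.$$
Let $M_j$ be the set of elements whose counter is at least $\gamma$, and put $\mathcal T_{j+1}=\operatorname{refine}(\mathcal T_j,M_j)$.

Resetting all counters after each step would give classical maximum marking.

**Theorem 1.** *For every $\gamma\in(0,1]$, each of the methods (G), (LS), (LS₀) and (DPG) with cumulative maximum marking satisfies (IO).*

The second theorem concerns the Galerkin method with $f\in L^2$ and the usual quantities
$$\eta(T)^2=h_T^2\|f+\Delta u_h\|_T^2+h_T\|[\partial_nu_h]\|_{\partial T\cap\Omega}^2,$$
$$\operatorname{err}(\mathcal T)^2=\|\nabla(u-u_h)\|^2+\sum_{T\in\mathcal T}h_T^2\|f-\Pi f\|_T^2 .\tag{1}$$

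**Theorem 2.** *For all $d\ge2$ and $p\ge1$, both of the following algorithms satisfy (IO) for the total error (1).*

*(a) Dörfler marking with any $\theta\in(0,1)$. The set $M_j$ satisfies $\eta_j(M_j)^2\ge\theta\,\eta_j(\mathcal T_j)^2$ and has minimal cardinality up to a fixed factor. The next mesh is $\operatorname{refine}(\mathcal T_j,M_j)$.*

*(b) Maximum marking with any $\gamma\in(0,1]$, that is, $M_j=\{T:\eta_j(T)^2\ge\gamma\max_{T'}\eta_j(T')^2\}$. Marked elements and their facet neighbours are bisected uniformly $b$ times, and conformity is restored. Here $b$ is a fixed number of bisections that creates a vertex inside a simplex and inside each of its facets.*

## 3. Standard local estimates

For fixed $k$ and $g\in H^{-1}(\Omega)$,
$$\sum_T\|g\|_{-1,\omega_T^k}^2\lesssim\|g\|_{-1}^2 .\tag{2}$$
To see this, test $g$ with the sum of its local Riesz representatives and use the bounded overlap of the patches.

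Assign each vertex, including those on the boundary, to one element containing it. Let $\varphi_T$ be the sum of the hat functions assigned to $T$. Then $\sum_T\varphi_T=1$, and for $w\in H_0^1(\Omega)$,
$$|\langle g,\varphi_Tw\rangle|\lesssim\|g\|_{-1,\omega_T}\big(\|\nabla w\|_{\omega_T}+h_T^{-1}\|w\|_{\omega_T}\big).\tag{3}$$

The local best error
$$e(T)=\min_{\pi\in\mathbb P_p}\|\nabla(u-\pi)\|_T$$
depends on $T$ but not on the surrounding mesh.

**Lemma 3** (Veeser [V]). *There is $Iu\in V(\mathcal T)$ such that, for all $T\in\mathcal T$,*
$$\|\nabla(u-Iu)\|_T+h_T^{-1}\|u-Iu\|_T\lesssim e(N(T)).$$

*Proof.* Let $\pi_T$ attain $e(T)$ and have the same mean on $T$ as $u$. The Poincaré and trace inequalities give
$$h_T^{-1}\|u-\pi_T\|_T+h_T^{-1/2}\|u-\pi_T\|_{\partial T}\lesssim e(T).$$
Hence $|\pi_T-\pi_{T'}|\lesssim h_T^{1-d/2}(e(T)+e(T'))$ on a common facet, and $|\pi_T|\lesssim h_T^{1-d/2}e(T)$ on a boundary facet.

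At each interior Lagrange node, let $Iu$ equal $\pi_T$ for one element $T$ containing it. At boundary nodes let $Iu=0$. Since $\Omega$ is Lipschitz, the elements containing a node are connected through facets containing it, and each boundary node lies on a boundary facet. Thus $|Iu-\pi_T|\lesssim h_T^{1-d/2}e(N(T))$ at all nodes of $T$. Scaling and the triangle inequality finish the proof. ∎

We also use [EGSV, Theorem 3.2]. For $d\in\{2,3\}$ and $\sigma\in H(\operatorname{div};\Omega)$, there is $\tau\in RT(\mathcal T)$ with $\operatorname{div}\tau=\Pi\operatorname{div}\sigma$ and
$$\|\sigma-\tau\|_T^2\lesssim\sum_{T'\in N(T)}\Big(\min_{\xi\in\mathbb P_{p-1}^d}\|\sigma-\xi\|_{T'}^2+h_{T'}^2\|(1-\Pi)\operatorname{div}\sigma\|_{T'}^2\Big).\tag{4}$$

## 4. Regularization on two unrelated meshes

For arbitrary $\mathcal T,\mathcal T_*\in\mathbb T$, put
$$R=\mathcal T\cap\mathcal B(\mathcal T_*).$$
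These are the elements of $\mathcal T$ that the competitor $\mathcal T_*$ bisects. Every other element of $\mathcal T$ is contained in an element of $\mathcal T_*$.

**Lemma 4.** *Let $f\in H^{-1}(\Omega)$ and $d\in\{2,3\}$.*

*(a) $\|f-Qf\|_{-1}\simeq\operatorname{osc}(\mathcal T)\lesssim\|\nabla u-\tau\|$ for every $\tau\in RT(\mathcal T)$.*

*(b) $\operatorname{osc}(\mathcal T\setminus N^2(R))\lesssim\operatorname{osc}_*(\mathcal T_*)$.*

*(c) There is $\tau\in RT(\mathcal T)$ with $\operatorname{div}\tau=-Qf$ and*
$$\|\nabla u-\tau\|_T\lesssim e(N(T))+\operatorname{osc}(N^3(T))\qquad(T\in\mathcal T).$$

*Proof.* **Step 1: properties of $K$.** From $\Pi B=\Pi$ we get $\Pi K=\Pi$, and hence $K^2=K$. The function $Kv$ is a piecewise polynomial in $H_0^1(\Omega)$, and scaling gives $\|Kv\|_T\lesssim\|v\|_{\omega_T}$.

If $T$ has no boundary vertex, then $K1=1$ on $T$, and we apply the Poincaré inequality on $\omega_T$. Otherwise we apply the Friedrichs inequality there. With an inverse estimate, this gives
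$$h_T^{-1}\|v-Kv\|_T+\|\nabla(v-Kv)\|_T\lesssim\|\nabla v\|_{\omega_T}\qquad(v\in H_0^1(\Omega)).\tag{5}$$

**Step 2: local quasi-optimality.** Let $g\in L^2(\Omega)$ be a polynomial of degree at most $p-1$ on each element of $N^2(T)$. For $v\in H_0^1(\omega_T)$ we have $v-Kv\in H_0^1(\omega_T^2)$ and $\Pi(v-Kv)=0$. Therefore
$$\langle f-Qf,v\rangle=\langle f,v-Kv\rangle=\langle f-g,v-Kv\rangle .$$
By (5),
$$\operatorname{osc}(T)\lesssim\|f-g\|_{-1,\omega_T^2}.\tag{6}$$

**Step 3: a local lifting.** Since $K^2=K$, we have $\langle f-Qf,Kv\rangle=0$. Thus, for $v\in H_0^1(\Omega)$,
$$\langle f-Qf,v\rangle=\sum_T\langle f-Qf,\varphi_T(v-Kv)\rangle .$$
The $T$-th term is linear in $v$. By (3) and (5), it is bounded by $C\operatorname{osc}(T)\|\nabla v\|_{\omega_T^2}$. By the Hahn–Banach and Riesz theorems, it equals $(\chi_T,\nabla v)$ for a field $\chi_T$ that vanishes outside $\omega_T^2$ and satisfies $\|\chi_T\|\lesssim\operatorname{osc}(T)$. The sum $\chi=\sum_T\chi_T$ satisfies
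$$\langle f-Qf,v\rangle=(\chi,\nabla v),\qquad\|\chi\|_T\lesssim\operatorname{osc}(N^2(T)).\tag{7}$$

**Step 4: conclusion.** The equivalence in (a) follows from (2) and (7). For the last bound in (a), take $g=-\operatorname{div}\tau$ in (6), sum using (2), and note that $\|f+\operatorname{div}\tau\|_{-1}\le\|\nabla u-\tau\|$.

For (b), let $T\notin N^2(R)$. Every element of $N^2(T)$ lies in an element of $\mathcal T_*$, so $g=Q_*f$ is admissible in (6). Sum using (2), and apply (a) on $\mathcal T_*$.

For (c), the field $\sigma=\nabla u-\chi$ has $\operatorname{div}\sigma=-Qf\in\mathbb P_{p-1}(\mathcal T)$. Apply (4) to $\sigma$. The divergence terms vanish, so
$$\|\nabla u-\tau\|_T\lesssim e(N(T))+\|\chi\|_{\omega_T}.$$
Now use (7). ∎

## 5. Proof of Theorem 1

### 5.1 A comparison inequality

**Proposition 5.** *For each of the four methods, $\eta(\mathcal T)\simeq\operatorname{err}(\mathcal T)$. Moreover, with $k=5$,*
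$$\eta(\mathcal T)^2\le C_0\big(\eta(N^k(R))^2+\eta_*(\mathcal T_*)^2\big)\qquad\text{for all }\mathcal T,\mathcal T_*\in\mathbb T.\tag{8}$$

*Proof.* Define a local quantity $x$ as follows.

| Method | $x(T)^2$ |
|---|---|
| (G) | $e(T)^2$ |
| (LS) | $e(T)^2+\operatorname{osc}(T)^2$ |
| (LS₀) | $e(T)^2+\lVert f-\Pi f\rVert_T^2$ |
| (DPG) | $e(T)^2+\lVert u-\Pi u\rVert_T^2+\operatorname{osc}(T)^2$ |

In every case,
$$x(\mathcal T\setminus N^2(R))\lesssim x_*(\mathcal T_*).\tag{9}$$
For the oscillation, this is Lemma 4(b). The other terms are errors of best polynomial approximation. For these, use on each $T\notin R$ the best polynomial of the element of $\mathcal T_*$ that contains $T$.

We shall verify that
$$x(\mathcal T)\lesssim\operatorname{err}(\mathcal T)\lesssim\eta(\mathcal T),\tag{10}$$
$$\eta(\mathcal T)^2\lesssim\sum_T\eta(T)\,x(N^3(T)).\tag{11}$$

These two bounds imply the proposition. By Cauchy–Schwarz, (11) gives $\eta(\mathcal T)\lesssim x(\mathcal T)$, so the three quantities in (10) are equivalent. If $T\notin N^5(R)$, then $N^3(T)$ is disjoint from $N^2(R)$. Splitting the sum in (11) and using (9), we obtain
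$$\eta(\mathcal T)^2\lesssim\eta(N^5(R))\,x(\mathcal T)+\eta(\mathcal T)\,x_*(\mathcal T_*).$$
Now (10), applied on both meshes, gives (8).

**Method (G).** Galerkin orthogonality, (3) and Lemma 3 give
$$\operatorname{err}^2=\sum_T\langle f+\Delta u_h,\varphi_T(u-Iu)\rangle\lesssim\sum_T\eta(T)\,e(N^2(T)).$$
Also $e(\mathcal T)\le\operatorname{err}$, and $\eta(\mathcal T)\lesssim\operatorname{err}$ by (2). These bounds yield (10) and (11).

**Inequality (11) for the other methods.** Each method minimizes a sum $\sum_T\|r_T(\mathbf w)\|^2$, where $r_T$ is an affine map into a Hilbert space. For the minimizer $\mathbf u_h$ and every trial function $\mathbf w$, the normal equations give
$$\mu(\mathcal T)^2=\sum_T\big(r_T(\mathbf u_h),r_T(\mathbf w)\big)\le\sum_T\mu(T)\,\|r_T(\mathbf w)\| .$$
Where oscillation is present, $\operatorname{osc}(T)^2\le\eta(T)x(T)$. It therefore suffices to find $\mathbf w$ with $\|r_T(\mathbf w)\|\lesssim x(N^3(T))$ for all $T$.

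- For (LS), take $\mathbf w=(Iu,\tau)$ with $\tau$ from Lemma 4(c). Then $\|r_T(\mathbf w)\|=\|\tau-\nabla Iu\|_T$.
- For (DPG), take $\mathbf w=(\Pi u,\nabla Iu,Iu,\tau)$ with the same $\tau$. Then $\|r_T(\mathbf w)\|\le\|\tau-\nabla Iu\|_T+\|Iu-\Pi u\|_T$.
- For (LS₀), take $\mathbf w=(Iu,\tau)$ with $\tau$ from (4) for $\sigma=\nabla u$. Then $\|r_T(\mathbf w)\|\le\|\tau-\nabla Iu\|_T+\|f-\Pi f\|_T$.

In each case the required bound follows from Lemma 3 together with Lemma 4(c) or (4).

**The first inequality in (10).** For (LS) and (LS₀), we have $e(T)\le\|\nabla(u-u_h)\|_T$. The data terms are bounded by Lemma 4(a) and by $\|f-\Pi f\|\le\|f+\operatorname{div}\sigma_h\|$, respectively.

For (DPG), use Lemma 4(a), the bound $\|u-\Pi u\|\le\|u-u_h\|$, and
$$e(T)\lesssim\min_{\xi\in\mathbb P_{p-1}^d}\|\nabla u-\xi\|_T\le\|\nabla u-\sigma_h\|_T .$$
The first bound here holds because the averaged Taylor operators $A_m$ are $L^2(T)$-bounded projections onto $\mathbb P_m$ with $\nabla A_p=A_{p-1}\nabla$.

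**The second inequality in (10).** On $H_0^1\times H(\operatorname{div})$ we have [CLMM]
$$\|\nabla v\|+\|\tau\|_{H(\operatorname{div})}\simeq\|\tau-\nabla v\|+\|\operatorname{div}\tau\| .$$
This settles (LS₀).

For the regularized methods, follow [FHK] and let $\tilde u\in H_0^1(\Omega)$ solve $-\Delta\tilde u=Qf$. By Lemma 4(a),
$$\|\nabla(u-\tilde u)\|=\|f-Qf\|_{-1}\lesssim\operatorname{osc}(\mathcal T).$$
It remains to bound the error relative to $\tilde u$ by $\mu(\mathcal T)$. For (LS), apply the norm equivalence to $(\tilde u-u_h,\nabla\tilde u-\sigma_h)$.

For (DPG), [GQ, Section 3] provides two uniformly bounded Fortin operators:

- $H^1(T)\to\mathbb P_{p+d}$, preserving element moments of degree $p-1$ and facet moments of degree $p$;
- $H(\operatorname{div};T)\to\mathbb P_{p+1}^d$, preserving element moments of degree $p-1$ and normal-trace moments against traces of $\mathbb P_p$.

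Integration by parts shows that $r_T(\mathbf u_h)(y,\xi)$ depends only on these moments. So the norm of $r_T(\mathbf u_h)$ on all of $H^1(T)\times H(\operatorname{div};T)$ is $\lesssim\mu(T)$. Stability of the ultraweak formulation [DG] now gives
$$\|\tilde u-u_h\|+\|\nabla\tilde u-\sigma_h\|\lesssim\mu(\mathcal T).\qquad∎$$

### 5.2 Counting the marked elements

**Proposition 6.** *Suppose an estimator satisfies (8) for some fixed $k$. Then cumulative maximum marking satisfies (IO) with $\eta$ in place of $\operatorname{err}$.*

*Proof.* Fix $\mathcal T_*$. Let $\mathcal Z$ be the union of the sets $N^k(S)$, taken over all $S\in\mathcal B(\mathcal T_*)$ and all meshes in $\mathbb T$ that contain $S$.

Fix $S$. By (M1), the simplices it contributes have size comparable to $h_S$ and lie within distance $Ch_S$ of $S$. They belong to boundedly many generations, and simplices of one generation have disjoint interiors. So there are boundedly many of them, and
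$$\#\mathcal Z\lesssim n(\mathcal T_*).$$

Fix $L$. Suppose first that $\eta_j(\mathcal T_j)^2>2C_0\,\eta_*(\mathcal T_*)^2$ for all $j<L$. Then (8) gives $\eta_j(\mathcal T_j)^2\le2C_0\,\eta_j(\mathcal T_j\cap\mathcal Z)^2$, that is,
$$\sum_{T\in\mathcal T_j}c_j(T)\le2C_0\sum_{T\in\mathcal T_j\cap\mathcal Z}c_j(T).$$

A simplex is marked at most once, and only when its counter has reached $\gamma$. No counter exceeds $2$, since increments are at most $1$ and an element is bisected as soon as its counter reaches $\gamma$. Hence
$$\gamma\sum_{j<L}\#M_j\le\sum_{j<L}\sum_{T\in\mathcal T_j}c_j(T)\le2C_0\sum_{j<L}\sum_{T\in\mathcal T_j\cap\mathcal Z}c_j(T)\le4C_0\,\#\mathcal Z .$$
By (M2), $n(\mathcal T_L)\lesssim n(\mathcal T_*)$.

Otherwise, $\eta_j(\mathcal T_j)^2\le2C_0\,\eta_*(\mathcal T_*)^2$ for some $j<L$. Apply (8) to $\mathcal T_L$ with competitor $\mathcal T_j$. In that case $R$ is empty, so
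$$\eta_L(\mathcal T_L)^2\le C_0\,\eta_j(\mathcal T_j)^2\le2C_0^2\,\eta_*(\mathcal T_*)^2 .$$
This dichotomy is (IO). ∎

Propositions 5 and 6 prove Theorem 1.

The marking rule is a deterministic analogue of sampling in proportion to squared error, as used for clustering in [ADK]. A different kind of memory appears in the tree algorithms of [BD].

**Remark.** Proposition 6 uses neither estimator reduction nor orthogonality. It applies to every estimator on $\mathbb T$ that, in the terminology of [CFPP], is stable, quasi-monotone, and discretely reliable on $k$ layers around the refined elements. Indeed, the elements refined in passing from $\mathcal T$ to $\hat{\mathcal T}=\mathcal T\vee\mathcal T_*$ are exactly those of $R$. The three properties then give
$$\eta(\mathcal T\setminus R)\lesssim\hat\eta(\hat{\mathcal T})+\eta(N^k(R))\lesssim\eta_*(\mathcal T_*)+\eta(N^k(R)),$$
which implies (8).

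## 6. Proof of Theorem 2

Let $E(\mathcal T)=\operatorname{err}(\mathcal T)^2$ be as in (1), and write $E_j=E(\mathcal T_j)$. The quantity $E$ does not increase under refinement. We use three known results on the residual estimator.

**(K1)** $\eta(\mathcal T)^2\simeq E(\mathcal T)$ [CKNS].

**(K2)** For Dörfler marking with any $\theta\in(0,1)$, there is $q<1$ such that $E_j\lesssim q^{j-\ell}E_\ell$ for all $j\ge\ell$ [CKNS, CFPP].

**(K3)** For every $\theta\in(0,1)$ there is $\kappa\in(0,1)$ with the following property. If $\hat{\mathcal T}\ge\mathcal T$ and $E(\hat{\mathcal T})\le\kappa E(\mathcal T)$, then some $D\subset\mathcal T$ satisfies
$$\eta(D)^2\ge\theta\,\eta(\mathcal T)^2,\qquad\#D\lesssim n(\hat{\mathcal T})-n(\mathcal T).$$

For small $\theta$, (K3) is the classical comparison lemma [CFPP, Proposition 4.12]. For all $\theta<1$, it is the extended comparison lemma of Diening and Storn, which they verify for this estimator in [DS, Section 3]. In both cases we have used (K1) to state it in terms of $E$. Only part (a) with large $\theta$ depends on [DS].

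The usual rate optimality proof applies (K3) to the overlay with an entire competitor mesh, so the same bisections are counted again at every step. We shall cut the competitor into pieces and count each piece a bounded number of times. The following relative of the lower diamond estimate of [DKS] makes this possible.

**Lemma 7.** *There is $C_1\ge1$ such that, for all $\mathcal T,\mathcal T'\in\mathbb T$,*
$$E(\mathcal T\wedge\mathcal T')\le C_1\big(E(\mathcal T)+E(\mathcal T')\big).$$

*Proof.* The best approximation property of $u_h$ and Lemma 3 give
$$E(\mathcal T)\simeq\sum_{T\in\mathcal T}\big(e(T)^2+h_T^2\|f-\Pi f\|_T^2\big).$$
Each summand depends on $T$ but not on the surrounding mesh. Every element of $\mathcal T\wedge\mathcal T'$ is an element of $\mathcal T$ or of $\mathcal T'$. ∎

**Lemma 8.** *Both algorithms satisfy*
$$\sum_{j\ge\ell}\eta_j(M_j)^2\lesssim E_\ell .\tag{12}$$
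*Moreover, there is $\kappa\in(0,1)$ such that, whenever $E_j>0$, $\hat{\mathcal T}\ge\mathcal T_j$ and $E(\hat{\mathcal T})\le\kappa E_j$,*
$$\#M_j\lesssim\big(n(\hat{\mathcal T})-n(\mathcal T_j)\big)\,\frac{\eta_j(M_j)^2}{E_j}.\tag{13}$$

*Proof.* **Dörfler marking.** Inequality (12) follows from (K1) and (K2). By (K3) and near-minimality, $\#M_j\lesssim n(\hat{\mathcal T})-n(\mathcal T_j)$. Since $\eta_j(M_j)^2\gtrsim E_j$, this gives (13).

**Maximum marking** (compare [Li]). Apply (K3) with a fixed small $\theta$. Then
$$E_j\lesssim\eta_j(D)^2\le\#D\,\max_T\eta_j(T)^2\le\#D\,\frac{\eta_j(M_j)^2}{\gamma\,\#M_j},$$
which gives (13).

For (12), we recall the discrete lower bound of [MNS]. Put $\delta=u_{j+1}-u_j$. For $v\in V(\mathcal T_{j+1})$,
$$(\nabla\delta,\nabla v)=\sum_T(f+\Delta u_j,v)_T-\sum_F([\partial_nu_j],v)_F ,\tag{14}$$
where the sums run over the elements and interior facets of $\mathcal T_j$.

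Let $M_j^+$ consist of the marked elements and their facet neighbours. Take the usual bubble function of an element $T\in M_j^+$, or of an interior facet $F$ of a marked element $T$. Let $\beta$ be its piecewise affine nodal interpolant on $\mathcal T_{j+1}$.

Then $0\le\beta\le1$ and $|\nabla\beta|\lesssim h_T^{-1}$, and $\beta$ vanishes outside the support of the bubble. Also $\beta\gtrsim1$ at the interior vertex created by the $b$ bisections, and hence within distance $ch_T$ of it. Therefore $\int\beta\pi^2\simeq\int\pi^2$ over $T$, respectively $F$, for all $\pi\in\mathbb P_{p-1}$. Moreover $\beta\pi\in V(\mathcal T_{j+1})$.

Test (14) with $\beta\pi$. First take $\pi=\Pi f+\Delta u_j$ on $T\in M_j^+$. Then take for $\pi$ the jump on $F$, extended constantly in the normal direction. This gives
$$h_T\|f+\Delta u_j\|_T\lesssim\|\nabla\delta\|_T+h_T\|f-\Pi f\|_T,$$
$$h_T^{1/2}\|[\partial_nu_j]\|_F\lesssim\sum_{T'\supset F}\big(\|\nabla\delta\|_{T'}+h_{T'}\|f+\Delta u_j\|_{T'}\big).$$
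Consequently,
$$\eta_j(M_j)^2\lesssim\|\nabla\delta\|^2+\sum_{T\in M_j^+}h_T^2\|f-\Pi f\|_T^2\lesssim E_j-E_{j+1}.$$
The last step uses Galerkin orthogonality and the fact that bisection multiplies $h_T^2$ by $2^{-2/d}$. Summation over $j$ gives (12). ∎

**Proof of Theorem 2.** Put $\rho=\kappa/(2C_1)<1$, and fix $L$ and $\mathcal T_*$. If $E(\mathcal T_*)\ge\rho E_L$, the conclusion of (IO) holds. So assume
$$E(\mathcal T_*)<\rho E_L .\tag{15}$$
We show that $n(\mathcal T_L)\lesssim n(\mathcal T_*)$.

Since $E_L>0$, the steps $j<L$ are partitioned into the blocks
$$\Lambda_i=\{j<L:\ \rho^{i+1}E_0<E_j\le\rho^iE_0\},\qquad i\ge0 .$$
Let $\ell_i$ be the first index $j\le L$ with $E_j\le\rho^iE_0$. Define
$$\mathcal S_i=\begin{cases}\mathcal T_*\wedge\mathcal T_{\ell_i}&\text{if $\ell_i$ exists},\\ \mathcal T_*&\text{otherwise.}\end{cases}$$
Then $\mathcal S_0\le\mathcal S_1\le\dots\le\mathcal T_*$. By Lemma 7, in both cases,
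$$E(\mathcal S_i)\le C_1\big(E(\mathcal T_*)+\rho^iE_0\big).$$

Let $j\in\Lambda_i$, and put $\hat{\mathcal T}=\mathcal T_j\vee\mathcal S_{i+2}$. By (15) and the definition of $\Lambda_i$,
$$E(\hat{\mathcal T})\le E(\mathcal S_{i+2})\le C_1(\rho E_j+\rho E_j)=\kappa E_j .$$
Since $\ell_i\le j$, we have $\mathcal S_i\le\mathcal T_j$. Therefore
$$n(\hat{\mathcal T})-n(\mathcal T_j)=\#\big(\mathcal B(\mathcal S_{i+2})\setminus\mathcal B(\mathcal T_j)\big)\le n(\mathcal S_{i+2})-n(\mathcal S_i).$$

Insert this into (13), sum over a nonempty block, and apply (12) with $\ell=\ell_i$:
$$\sum_{j\in\Lambda_i}\#M_j\lesssim\big(n(\mathcal S_{i+2})-n(\mathcal S_i)\big)\frac{E_{\ell_i}}{\rho^{i+1}E_0}\le\frac{n(\mathcal S_{i+2})-n(\mathcal S_i)}{\rho}.$$
The sum over $i$ telescopes, and we obtain
$$\sum_{j<L}\#M_j\lesssim\frac2\rho\,n(\mathcal T_*).$$

Finally, apply (M2). In case (b), step $j$ consists of $b$ calls of refine with at most $(d+2)2^b\,\#M_j$ marked simplices in total, so (M2) applies there too. Thus $n(\mathcal T_L)\lesssim n(\mathcal T_*)$. ∎

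## 7. Scope

As in [DKS], the theorems concern mesh cardinality with exact discrete solutions, not computational cost.

Methods (G), (LS) and (DPG) require local $H^{-1}$ norms involving the load, as does [CDN]. It suffices to know these norms up to fixed factors, since (8) is preserved under such changes. Method (LS₀) and Theorem 2 require only $L^2$ integrals.

Two variants are not settled here: classical maximum marking with one bisection per marked element, and Dörfler marking with the built-in minimum residual estimators.

## References

[ADK] A. Aggarwal, A. Deshpande, R. Kannan, Adaptive sampling for k-means clustering, APPROX-RANDOM 2009.

[B] P. Bringmann, Review and computational comparison of adaptive least-squares finite element schemes, arXiv:2209.06028.

[BD] P. Binev, R. DeVore, Fast computation in adaptive tree approximation, Numer. Math. 97 (2004).

[BDD] P. Binev, W. Dahmen, R. DeVore, Adaptive finite element methods with convergence rates, Numer. Math. 97 (2004).

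[CDN] A. Cohen, R. DeVore, R. H. Nochetto, Convergence rates of AFEM with $H^{-1}$ data, Found. Comput. Math. 12 (2012).

[CFPP] C. Carstensen, M. Feischl, M. Page, D. Praetorius, Axioms of adaptivity, Comput. Math. Appl. 67 (2014).

[CH] C. Carstensen, F. Hellwig, Optimal convergence rates for adaptive lowest-order discontinuous Petrov–Galerkin schemes, SIAM J. Numer. Anal. 56 (2018).

[CKNS] J. M. Cascón, C. Kreuzer, R. H. Nochetto, K. G. Siebert, Quasi-optimal convergence rate for an adaptive finite element method, SIAM J. Numer. Anal. 46 (2008).

[CLMM] Z. Cai, R. Lazarov, T. Manteuffel, S. McCormick, First-order system least squares for second-order partial differential equations: Part I, SIAM J. Numer. Anal. 31 (1994).

[CP] C. Carstensen, E.-J. Park, Convergence and optimality of adaptive least squares finite element methods, SIAM J. Numer. Anal. 53 (2015).

[D] W. Dahmen, Convergence of adaptive least squares finite element methods, arXiv:2611.10278.

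[DG] L. Demkowicz, J. Gopalakrishnan, Analysis of the DPG method for the Poisson equation, SIAM J. Numer. Anal. 49 (2011).

[DGS] L. Diening, L. Gehring, J. Storn, Adaptive mesh refinement for arbitrary initial triangulations, Found. Comput. Math. (2026).

[DKS] L. Diening, C. Kreuzer, R. Stevenson, Instance optimality of the adaptive maximum strategy, Found. Comput. Math. 16 (2016).

[DS] L. Diening, J. Storn, Optimal AFEM convergence for any bulk parameter smaller than one, arXiv:2610.39719.

[EGSV] A. Ern, T. Gudi, I. Smears, M. Vohralík, Equivalence of local- and global-best approximations, a simple stable local commuting projector, and optimal hp approximation estimates in H(div), IMA J. Numer. Anal. 42 (2022).

[FGN] M. Feischl, B. Gräßle, D. Niederkofler, Instance optimality of a space-time adaptive Radau method, arXiv:2611.40978.

[FHK] T. Führer, N. Heuer, M. Karkulik, MINRES for second-order PDEs with singular data, SIAM J. Numer. Anal. 60 (2022).

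[FP] T. Führer, D. Praetorius, A short note on plain convergence of adaptive least-squares finite element methods, arXiv:2005.11015.

[GQ] J. Gopalakrishnan, W. Qiu, An analysis of the practical DPG method, Math. Comp. 83 (2014).

[IP] M. Innerberger, D. Praetorius, Instance-optimal goal-oriented adaptivity, arXiv:1907.13035.

[KS] C. Kreuzer, M. Schedensack, Instance optimal Crouzeix–Raviart adaptive finite element methods for the Poisson and Stokes problems, arXiv:1404.3065.

[KV] C. Kreuzer, A. Veeser, Oscillation in a posteriori error estimation, Numer. Math. 148 (2021).

[Li] Y. Li, Rate optimality of AFEM with maximum marking, arXiv:2611.03387.

[MNS] P. Morin, R. H. Nochetto, K. G. Siebert, Data oscillation and convergence of adaptive FEM, SIAM J. Numer. Anal. 38 (2000).

[S1] R. Stevenson, Optimality of a standard adaptive finite element method, Found. Comput. Math. 7 (2007).

[S2] R. Stevenson, The completion of locally refined simplicial partitions created by bisection, Math. Comp. 77 (2008).

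[V] A. Veeser, Approximating gradients with continuous piecewise polynomial functions, Found. Comput. Math. 16 (2016).

**Acknowledgment of method.** The block counting in Section 6 was suggested by the argument in T. Zhang, Sparse recovery with orthogonal matching pursuit under RIP, IEEE Trans. Inform. Theory 57 (2011).
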